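# Integral homology of configuration spaces via divided powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knudsen computes the rational homology of the unordered configuration spaces of a manifold by a Chevalley–Eilenberg complex built from the cup product. We remove the restriction to characteristic zero. For every manifold and every prime $p$, we give an explicit complex computing the $p$-local homology of all of these spaces. It follows that their mod $p$ homology depends only on the mod $p$ cup product, and their integral homology only on the chain homotopy class of the integral cup product. As an application, we find all odd-primary Betti numbers of the braid groups of the torus.

## 1 Introduction

For an $n$-manifold $M$, let $B_k(M)$ be the space of $k$-element subsets of $M$. Knudsen [Kn1, Theorem 1.1] identifies $\bigoplus_kH_*(B_k(M);\mathbb Q)$ with the homology of the Lie algebra $H_c^{-*}(M;\mathcal L(\mathbb Q^w[n-1]))$. We prove an integral form of this theorem. The integral groups are finitely generated, so it suffices to treat one prime $p$ at a time. Put $R=\mathbb Z_{(p)}$.

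**Theorem 1.1.** *Let $M$ be an $n$-manifold, $p$ any prime, and $G$ any $R$-module.*

1. *If $n$ is even, then*
$$H^i(B_k(M);G)\cong H_{nk-i}\big(\mathcal C(k)\otimes G\big),\qquad \mathcal C=CE_p\otimes D\big(E(V)\oplus TE(W)\big).$$
2. *If $n$ is odd, then*
$$H^i(B_k(M);G)\cong H_{(n+1)k-i}\big(\mathcal C(k)\otimes G\big),\qquad \mathcal C=D\big(V[1]\oplus E(V[1])\big).$$

Here $\mathcal C(k)$ is the part of weight $k$. It is a finite complex of free $R$-modules, and its dual computes homology. The remaining terms are as follows.

* **The input.** A complex is *minimal* if its differential is divisible by $p$. We take $V$ and $W$ to be minimal complexes, of weights $1$ and $2$, equivalent to the Borel–Moore chains of $M$ with coefficients in the orientation sheaf $R^w$ and in $R$, respectively. We choose a chain map $\Delta:W\to V\otimes V$ representing the diagonal, that is, dual to the cup product.

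* **Divided powers.** The algebra $D(C)$ is generated by a basis of the complex $C$. It is polynomial on the generators of degree $0$, exterior on those of odd degree, and a divided power algebra on the others. We write $\gamma_m(x)=x^m/m!$. Multiplying out $\Delta$ gives a chain map $\delta:W\to D(V)$.

* **The Chevalley–Eilenberg factor.** Start with the graded algebra $D(V\oplus W[1])$, in which $\sigma w\in W[1]$ corresponds to $w\in W$. For each basis element $w$ of positive even degree and each $i\ge1$, adjoin an exterior generator $s_{w,i}$ of degree $p^i|w|+1$ and a divided power generator $t_{w,i}$ of degree $p^i|w|+2$, both of weight $2p^i$. The result is $CE_p$. Its differential is the derivation extending that of $V$ by
$$\begin{aligned}d(\sigma w)&=z_w:=\delta w-\sigma dw,\\ ds_{w,i}&=\gamma_{p^i}(z_w),\\ dt_{w,i}&=\gamma_{p^{i-1}}(z_w)^{p-1}s_{w,i-1}-c_is_{w,i}.\end{aligned}\tag{1}$$
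Here $s_{w,0}=\sigma w$, and $c_i=(p^i)!/((p^{i-1})!)^p$ is $p$ times a unit.

* **The universal factor.** Let $P(m,k)$ be the complex $R\xrightarrow{p}R$ in degrees $m$ and $m-1$ and weight $k$. Put
$$TC=C[1]\oplus\bigoplus_x\bigoplus_{i\ge1}P\big(p^i|x|+2,\;p^i\,\mathrm{wt}(x)\big),$$
where $x$ runs over the basis elements of $C$ of positive even degree. Let $\iota_d$ be a generator of degree $d$ and weight $1$. Define complexes $E_d$ by $E_0=0$ and
$$T(R\iota_d\oplus E_d)=R\iota_{d+1}\oplus E_{d+1}.$$
Finally, $E(C)=\bigoplus_xE_{|x|}$, where $x$ runs over a basis of $C$ and the weights in the summand indexed by $x$ are multiplied by $\mathrm{wt}(x)$.

For $G=\mathbb Q$, the complexes $P(m,k)$ become acyclic, each $t_{w,i}$ cancels $s_{w,i}$, and the dual of Knudsen's complex remains. In general, the universal factor depends only on the mod $p$ Betti numbers of $M$, twisted and untwisted. We obtain the following extension of [Kn1, Corollary 1.2].

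**Corollary 1.2.** *The groups $H_*(B_k(M);\mathbb Z)$ depend only on $n$, $k$, and*

* *the graded group $H_*(M;\mathbb Z)$, if $n$ is odd;*
* *the cup product $C_c^*(M;\mathbb Z^w)^{\otimes2}\to C^*_c(M;\mathbb Z)$, as a pairing in the derived category of $\mathbb Z$, if $n$ is even.*

*For $n$ even, the groups $H_*(B_k(M);\mathbb F_p)$ depend only on $n$, $k$, and the cup product $H_c^*(M;\mathbb F_p^w)^{\otimes2}\to H_c^*(M;\mathbb F_p)$.*

In particular, Steenrod operations and Massey products in $M$ have no effect on the mod $p$ Betti numbers. If $M$ is closed and orientable with torsion-free cohomology, then the ring $H^*(M;\mathbb Z)$ determines $H_*(B_k(M);\mathbb Z)$. In the presence of torsion, the pairing on integral cohomology groups does not suffice in general (§5.2).

Away from characteristic zero, the homology of $B_k(M)$ is known for Euclidean space by Cohen [CLM], and with field coefficients when $n$ is odd or $p=2$ by Bödigheimer–Cohen–Taylor [BCT]. The main difficulty is the case of even $n$ and odd $p$. There Bianchi–Stavrou [BS] treat orientable surfaces with one boundary component, and their answer, in terms of Ext over a divided power algebra, anticipates the shape of $CE_p$. Results for small $k$ appear in [BHK], [CZ], and [Zh]. The general models of [Kn2] and [Pe] take as input considerably more than the cup product. Idrissi and Roca i Lucio have also constructed mod $p$ point-set models for parallelizable manifolds; see the introduction of [IR].

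The closed torus illustrates what was known. Idrissi and Roca i Lucio [IR] show, for odd $p$, that there is no $p$-torsion for $k<2p$, and that $H_{2p-2}(B_{2p})$ has $p$-torsion exactly when $p\ge5$. Theorem 1.1 gives the Betti numbers in all degrees for all $k$.

**Theorem 1.3.** *Let $\mathcal P_p=\sum_{i,k}\dim H_i(B_k(S^1\times S^1);\mathbb F_p)\,x^iy^k$, and let*
$$\mathcal P_0=1+\frac{y(1+x)^2(1+x^3y^3)}{(1-y)(1-x^2y^2)^2},\qquad \Pi_p=\prod_{i\ge1}\frac{1+x^{2p^i-1}y^{2p^i}}{1-x^{2p^i-2}y^{2p^i}}.$$
*Then*
$$\mathcal P_p=\mathcal P_0\,\Pi_p\quad(p\ge5),\qquad \mathcal P_3=\Big(\mathcal P_0-\frac{(1+x)x^4y^6}{1-y^3}\Big)\Pi_3.$$

The series $\mathcal P_0$ records the rational Betti numbers, which are known (see [DK]).

Our starting point is due to Randal-Williams [RW], who presents the compactified configuration spaces as a derived quotient of one free commutative monoid by another. A related spectral sequence goes back to Bödigheimer–Cohen–Milgram [BCM]; see also [Ka]. Randal-Williams evaluates the quotient rationally and suggests using it for other coefficients. The homology of the two free monoids is known from Cartan [Ca] and Milgram [Mi], and what we add is control of the map between them. Because this map is quadratic, it kills Cartan's operations. We use this vanishing to split the derived quotient at the level of $p$-local chains. The odd-dimensional case needs no such argument and follows quickly from classical results.

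In §2–3 we set up the algebra. In §4 we prove Theorem 1.1, together with twisted and relative versions, assuming two facts about operations. Examples occupy §5, and §6 proves the two deferred facts.

**Conventions.**

1. A manifold is the interior of a compact smooth manifold with possibly empty boundary.
2. Complexes over $R$ are non-negatively graded, carry a weight grading, and are free of finite rank in each bidegree. Each is homotopy equivalent to a minimal complex. By Nakayama's lemma, a map that is a quasi-isomorphism mod $p$ is a quasi-isomorphism, hence a homotopy equivalence.
3. An *algebra* is such a complex with a graded commutative product and with weight zero part $R$. Simplicial algebras over $R$ are commutative and satisfy the same conditions levelwise. Generating complexes have positive weight.

## 2 Divided Powers and Simplicial Algebras

### 2.1 Divided algebras

Call an algebra $A$ *divided* if $x^m\in m!A$ whenever $x$ has positive even degree. Our algebras are torsion-free, so $\gamma_m(x)$ is then uniquely defined and is preserved by algebra maps. The algebra $D(C)$ is divided, and a chain map from $C$ to a divided algebra extends uniquely to an algebra map on $D(C)$. We have
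$$D(C\oplus C')=D(C)\otimes D(C'),\qquad d\gamma_m(x)=dx\cdot\gamma_{m-1}(x),$$
and the binomial formula gives
$$\gamma_m(x+py)\equiv\gamma_m(x)\pmod p.\tag{2}$$

### 2.2 Simplicial algebras

Let $N$ denote normalized chains, formed as the quotient by degenerate elements, and let $K$ be its Dold–Kan inverse. If $\mathcal A$ is a simplicial algebra, then $N\mathcal A$ is an algebra under the shuffle product. It is divided: for $x$ of positive even degree, $\Sigma_m$ freely permutes the shuffles occurring in $x^m$ without changing the corresponding terms.

Put $S(C)=N\,\mathrm{Sym}(KC)$, with $\mathrm{Sym}$ applied levelwise. Levelwise functors preserve simplicial homotopies, so $S$ preserves homotopy equivalences. By the Eilenberg–Zilber theorem, $S(C)\otimes S(C')\to S(C\oplus C')$ is a quasi-isomorphism. A chain map $C\to N\mathcal A$ induces $\mathrm{Sym}(KC)\to\mathcal A$, and hence algebra maps $D(C)\to S(C)\to N\mathcal A$.

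A class $\theta\in\pi_*\mathrm{Sym}^m(K\mathbb F_p\iota_d)$ is an *operation of weight $m$*. It acts naturally on simplicial commutative $\mathbb F_p$-algebras: for $y\in\pi_d\mathcal A$, the class $\theta(y)$ is the image of $\theta$ under a map $\mathrm{Sym}(K\mathbb F_p\iota_d)\to\mathcal A$ representing $y$.

### 2.3 Bar constructions

For an algebra map $A'\to A$, let $\mathrm{Bar}(A,A')$ be the normalized bar construction computing $A\otimes^{\mathbb L}_{A'}R$. It is an algebra under the shuffle product and preserves quasi-isomorphisms. The algebra $\mathrm{Bar}(A'):=\mathrm{Bar}(R,A')$ is divided, by the shuffle argument above. We use two standard facts (see [EM], [Ca]).

**(B1)** For a map $\mathcal A'\to\mathcal A$ of simplicial algebras, let $\mathcal A/\!/\mathcal A'$ be the diagonal of the simplicial bar construction, with $q$-simplices $\mathcal A_q\otimes(\mathcal A'_q)^{\otimes q}$. The shuffle map is a natural quasi-isomorphism $\mathrm{Bar}(N\mathcal A,N\mathcal A')\to N(\mathcal A/\!/\mathcal A')$ of algebras under $N\mathcal A$.

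**(B2)** There is an equivalence $\mathrm{Bar}(A,A'\otimes A'')\simeq\mathrm{Bar}(\mathrm{Bar}(A,A'),A'')$. If $A''\to A$ factors through the augmentation, the latter is $\mathrm{Bar}(A,A')\otimes\mathrm{Bar}(A'')$.

**Proposition 2.1.** *Let $\mathcal A$ be a simplicial algebra and $f:C\to N\mathcal A$ a chain map. Up to equivalence, $\mathrm{Bar}(N\mathcal A,S(C))$ and $\mathrm{Bar}(N\mathcal A,D(C))$ each depend only on the chain homotopy class of $f$.*

*Proof.* A chain homotopy from $f_0$ to $f_1$ gives a simplicial map $KC\to\mathcal A^{\Delta^1}$, and hence algebra maps $D(C)\to S(C)\to N(\mathcal A^{\Delta^1})$. The two evaluations $N(\mathcal A^{\Delta^1})\to N\mathcal A$ are quasi-isomorphisms of algebras, and they carry these maps to the ones induced by $f_0$ and $f_1$. ∎

We call the generators of $P(m,k)$ in degrees $m$ and $m-1$ its *top* and *bottom* generators.

**Proposition 2.2.** *A chain map $f:P(m,k)\to C$ is nullhomotopic if the image of the top generator is a boundary mod $p$.*

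*Proof.* Call the generators $e$ and $e'$, with $de=pe'$, and write $f(e)=d\alpha+p\beta$. Then $pf(e')=p\,d\beta$, so $f(e')=d\beta$. Thus $e\mapsto\alpha$, $e'\mapsto\beta$ is a nullhomotopy. ∎

## 3 Calculations

The results of §3.1–3.2 are Cartan's [Ca], in the weight graded form relevant to symmetric products [Mi]. We give proofs because we need the specific maps.

### 3.1 The bar construction of a divided power algebra

We use the classical calculation that, for $a$ of even degree, the homology of the bar construction of $\mathbb F_p[a]/(a^p)$ has basis
$$[a]^\epsilon\,\gamma_m[a^{p-1}|a],\qquad\epsilon\in\{0,1\},\ m\ge0.\tag{3}$$

**Proposition 3.1.** *Let $C$ be minimal and concentrated in positive degrees. There is a quasi-isomorphism of algebras $D(TC)\to\mathrm{Bar}(D(C))$. It sends $\sigma x$ to $[x]$, and it sends the top generator of the summand indexed by $(x,i)$ to $[a^{p-1}|a]$, where $a=\gamma_{p^{i-1}}(x)$.*

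*Proof.* The differential of $D(C)$ is divisible by $p$, and $a^p=c_i\gamma_{p^i}(x)$. So we may send the bottom generator to $p^{-1}d[a^{p-1}|a]$. This defines a chain map on $TC$, and hence an algebra map on $D(TC)$.

Filter the target by internal degree, that is, by the sum of the degrees of the entries. Filter the source multiplicatively, placing $\sigma x$ in filtration $|x|$ and both generators indexed by $(x,i)$ in filtration $p^i|x|$. Our map is filtered, and its associated graded is the same map for $C$ with zero differential. By the Eilenberg–Zilber theorem, we may therefore assume that $C=Rx$.

If $|x|$ is odd, the map is an isomorphism, since $\gamma_m[x]=[x|\cdots|x]$. If $|x|$ is even, then $D(C)/p=\bigotimes_{i\ge0}\mathbb F_p[a_i]/(a_i^p)$ with $a_i=\gamma_{p^i}(x)$. The bottom generator indexed by $(x,i)$ maps to a unit multiple of $[a_i]$. By (3), the map is a quasi-isomorphism mod $p$. ∎

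### 3.2 Free simplicial algebras

For $d\ge0$, we construct quasi-isomorphisms of algebras
$$D(R\iota_d\oplus E_d)\longrightarrow S(R\iota_d)\tag{4}$$
fixing $\iota_d$. For $d=0$, both sides are polynomial on $\iota_0$.

For a simplicial module $X$ we have $R/\!/\mathrm{Sym}(X)=\mathrm{Sym}(\Sigma X)$, where $\Sigma X$ is the suspension, with $q$-simplices $X_q^{\oplus q}$. Thus (B1) and an equivalence $\Sigma KR\iota_d\to KR\iota_{d+1}$ give a quasi-isomorphism of algebras
$$\mathrm{Bar}(S(R\iota_d))\to S(R\iota_{d+1}),\qquad[\iota_d]\mapsto\iota_{d+1}.$$
In particular, the homology of $S(R\iota_1)$ is exterior on $\iota_1$. Since $E_1=0$, this gives (4) for $d=1$. Given (4) for some $d\ge1$, Proposition 3.1 supplies the next case as the composite
$$D(T(R\iota_d\oplus E_d))\to\mathrm{Bar}(D(R\iota_d\oplus E_d))\to\mathrm{Bar}(S(R\iota_d))\to S(R\iota_{d+1}).$$

The complex $E_d$ is a sum of complexes $P(m,p^j)$ with $j\ge1$. The image under (4) of the top generator of such a summand is a cycle mod $p$, so it defines an operation of weight $p^j$. We call these the *Cartan operations*.

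**Proposition 3.2.** *Let $C$ be minimal. There is a chain map $e:E(C)\to S(C)$ such that*

1. *the induced map $D(C\oplus E(C))\to S(C)$ is a quasi-isomorphism; and*
2. *mod $p$, the image of each top generator represents $\theta(x)$ for some Cartan operation $\theta$ and basis element $x$ of $C$.*

*Proof.* Let $C'$ be $C$ with zero differential. Applying (4) to each basis element gives a map $e':E(C)\to S(C')$ with both properties.

Recall that $(KC)_q=\bigoplus_{[q]\twoheadrightarrow[j]}C_j$. Give the summands $C_j$ *level* $j$, and extend this grading multiplicatively to the symmetric algebra. The degeneracies of $KC$ and $KC'$ agree, and their faces differ by terms that lower the level and are divisible by $p$. Hence $S(C)=S(C')$ as graded algebras, and the two differentials differ by terms of the same kind.

On top generators put $e=e'$. Send each bottom generator to $p^{-1}$ times the differential, in $S(C)$, of the image of its top generator. This is a chain map satisfying the second property.

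Give a generator of $E_{|x|}$ whose weight before rescaling is $m$ the level $m|x|$. Then $D(C\oplus E(C))\to S(C)$ respects the filtration by level, which is finite in each bidegree. Its associated graded is the quasi-isomorphism $D(C'\oplus E(C))\to S(C')$. ∎

### 3.3 The Chevalley–Eilenberg factor

The map $\delta$ extends to an algebra map $D(W)\to D(V)$. The next argument uses a resolution of the kind introduced by Tate [Ta].

**Proposition 3.3.** *There is an equivalence $\mathrm{Bar}(D(V),D(W))\simeq CE_p$.*

*Proof.* Define an algebra $F$ in the same way as $CE_p$, but with $D(W)$ in place of $D(V)$ and with $z_w=w-\sigma dw$. In both cases $z_w$ is a cycle, and $\gamma_{p^{i-1}}(z_w)^p=c_i\gamma_{p^i}(z_w)$, so (1) does define a differential. We have $CE_p=D(V)\otimes_{D(W)}F$.

The $D(W)$-module $F$ is semifree, as one sees by ordering the monomials in the adjoined generators first by weight and then by degree. It remains to show that $F\to R$ is a quasi-isomorphism, which we check mod $p$. By (2), $F/p$ is a tensor product of complexes of three types:

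* $\mathbb F_p[w]\otimes\Lambda(\sigma w)$ with $d\sigma w=w$, for $|w|=0$;
* $\Lambda(w)\otimes\Gamma(\sigma w)$ with $d\sigma w=w$, for $|w|$ odd;
* $\mathbb F_p[a]/(a^p)\otimes\Lambda(s)\otimes\Gamma(t)$ with $ds=a$ and $dt=a^{p-1}s$, where $a=\gamma_{p^i}(w)$, $s=s_{w,i}$, $t=t_{w,i+1}$, and $i\ge0$.

Here $\Gamma$ denotes a divided power algebra. Each of these complexes is a resolution of $\mathbb F_p$. ∎

## 4 Configuration Spaces

### 4.1 A simplicial model

Let $(X,X')$ be a pair of finite ordered simplicial complexes, regarded as simplicial sets, and put $Y=|X|\setminus|X'|$. Let $L$ be a local system of infinite cyclic groups on $|X|$. It determines a local system $L_k$ on $B_k(Y)$, with fiber $\bigotimes_iL_{y_i}$ at $\{y_1,\dots,y_k\}$.

Let $\mathcal V$ and $\mathcal W$ be the simplicial modules of chains of $(X,X')$ with coefficients in $L\otimes R$ and in $R$, placed in weights $1$ and $2$. Thus $\mathcal W_q$ has basis $X_q\setminus X_q'$, and $\mathcal V_q$ has a corresponding basis $\{\ell_x\}$, where $\ell_x$ generates $L$ over the simplex $x$. Since $\ell_x$ is unique up to sign, the diagonal
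$$\mathcal W\to\mathcal V\otimes\mathcal V,\qquad x\mapsto\ell_x\otimes\ell_x,$$
is a well-defined simplicial map. It induces $\mathrm{Sym}(\mathcal W)\to\mathrm{Sym}(\mathcal V)$, and we set
$$\mathcal Q=\mathrm{Sym}(\mathcal V)\otimes_{\mathrm{Sym}(\mathcal W)}R.$$

The following is a linear version of Randal-Williams's presentation [RW, Theorem 1.1], with local coefficients.

**Proposition 4.1.**

1. *The Borel–Moore homology of $B_k(Y)$ with coefficients in $L_k\otimes G$ is computed by $N\mathcal Q(k)\otimes G$. With coefficients in $L_k\otimes\mathrm{sgn}\otimes G$, it is computed by $N\Lambda^k(\mathcal V)\otimes G$.*
2. *The map $\mathrm{Sym}(\mathcal V)/\!/\mathrm{Sym}(\mathcal W)\to\mathcal Q$ is a weak equivalence.*

*Proof.* Let $Z\subset X^k$ be the simplicial subset of tuples having a repeated entry or an entry in $X'$. The complement $|X^k|\setminus|Z|$ is the ordered configuration space of $Y$. It is a finite union of open cells, which $\Sigma_k$ permutes freely. The cellular Borel–Moore complex of $B_k(Y)$ is therefore obtained by taking coinvariants in the normalized chains of $(X^k,Z)$.

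With coefficients in $L^{\boxtimes k}$, the simplicial module of chains of $(X^k,Z)$ is the quotient of $\mathcal V^{\otimes k}$ by the basis tensors with a repeated factor. Its coinvariants are $\mathcal Q(k)$, and its sign-twisted coinvariants are $\Lambda^k(\mathcal V)$. This proves the first claim.

In each simplicial degree, $\mathrm{Sym}(\mathcal W)\to\mathrm{Sym}(\mathcal V)$ is the inclusion $R[\ell_x^2]\subset R[\ell_x]$ of polynomial rings. The target is free over the source, which gives the second claim. ∎

### 4.2 The main result

Choose homotopy equivalences $W\to N\mathcal W$ and $N\mathcal V\to V$ with $V$ and $W$ minimal. Let $\Delta$ be any chain map homotopic to the composite
$$W\to N\mathcal W\to N(\mathcal V\otimes\mathcal V)\to N\mathcal V\otimes N\mathcal V\to V\otimes V,$$
whose third arrow is the Alexander–Whitney map. Define $\delta$ and $CE_p$ from these data as in §1.

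**Theorem 4.2.** *There is a weight preserving equivalence*
$$N\mathcal Q\simeq CE_p\otimes D\big(E(V)\oplus TE(W)\big).$$

For odd $p$, the proof uses two facts from §6. Cartan operations are additive (Proposition 6.1). They also annihilate any product $xy$ in which $|y|>0$ and either $|x|>0$ or $x^p=0$ (Proposition 6.2).

*Proof.* **Step 1: minimal models.** By Proposition 4.1, (B1), and the homotopy invariance of $S$, we have $N\mathcal Q\simeq\mathrm{Bar}(S(V),S(W))$. The map $S(W)\to S(V)$ is induced by
$$W\to N\mathcal W\to N(\mathcal V\otimes\mathcal V)\to N\mathrm{Sym}^2(\mathcal V)\to S(V).$$
The Alexander–Whitney map is homotopy inverse to the shuffle map, so this composite is homotopic to $W\xrightarrow{\delta}D(V)\to S(V)$. By Proposition 2.1, we may use the latter map instead.

**Step 2: generators of degree zero.** Since $H_0(X,X';R)$ is free and $W$ is minimal, the differential $W_1\to W_0$ vanishes. Hence $W=W_0\oplus W_+$ as complexes, with $W_+$ in positive degrees and $E(W)=E(W_+)$. Put
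$$\mathcal A=\mathrm{Sym}(KV)/\!/\mathrm{Sym}(KW_0).$$
Then $\mathrm{Sym}(KV)/\!/\mathrm{Sym}(KW)=\mathcal A/\!/\mathrm{Sym}(KW_+)$. By (B1) and Proposition 3.2,
$$N\mathcal Q\simeq\mathrm{Bar}\big(N\mathcal A,\;D(W_+\oplus E(W))\big).\tag{5}$$

The space $V_0/p=H_0(X,X';L/p)$ is spanned by classes of vertices. The square of such a class lies in the image of $\delta$, so it vanishes in $\pi_0(\mathcal A/p)$. Since the Frobenius is additive,
$$v^p=0\ \text{ in }\pi_0(\mathcal A/p)\quad\text{for all }v\in V_0/p.\tag{6}$$

**Step 3: the map $E(W)\to N\mathcal A$ is nullhomotopic.** By Propositions 2.2 and 3.2 and the naturality of operations, it suffices to prove that
$$\theta(\delta w)=0\quad\text{in }\pi_*(\mathcal A/p)$$
for each basis element $w\in W_+$ and each Cartan operation $\theta$.

Suppose that $p$ is odd. Every element of $V/p$ is a cycle, so the class $\delta w$ is a sum of products $v'v''$ of classes from $V/p$. Since $|w|>0$, we may arrange that $|v''|>0$ in each term. If $|v'|=0$, then $(v')^p=0$ by (6). Propositions 6.1 and 6.2 give $\theta(\delta w)=\sum\theta(v'v'')=0$.

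Suppose that $p=2$. Mod $2$, the map $\Delta$ is dual to the cup product on cohomology, so $\Delta w$ is a symmetric tensor. It is therefore a sum of terms $v'\otimes v''+v''\otimes v'$ and terms $v\otimes v$ with $|v|>0$. All of these multiply to zero in $D(V)/2$. Thus $\delta w=0$ mod $2$, and $\theta(0)=0$ because $\theta$ has positive weight.

**Step 4: splitting.** By Step 3 and Proposition 2.1, we may replace the map $E(W)\to N\mathcal A$ in (5) by zero, leaving the map on $W_+$ unchanged. Note that $S(W_0)=D(W_0)$ and that $D(W)\to S(V)$ factors through $D(V)$. We obtain
$$\begin{aligned}
N\mathcal Q&\simeq\mathrm{Bar}(N\mathcal A,D(W_+))\otimes\mathrm{Bar}(D(E(W)))&&\text{(B2)}\\
&\simeq\mathrm{Bar}(S(V),D(W))\otimes\mathrm{Bar}(D(E(W)))&&\text{(B1), (B2)}\\
&\simeq\mathrm{Bar}(D(V),D(W))\otimes D(E(V))\otimes\mathrm{Bar}(D(E(W)))&&\text{(Prop. 3.2)}\\
&\simeq CE_p\otimes D(E(V))\otimes D(TE(W))&&\text{(Props. 3.3, 3.1).}
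\end{aligned}$$
This is the claimed equivalence. ∎

*Proof of Theorem 1.1.* Let $(X,X')$ triangulate $(\overline M,\partial\overline M)$, where $\overline M$ is compact with interior $M$, and let $L=\mathbb Z^w$. The orientation system of the $nk$-manifold $B_k(M)$ is $L_k\otimes\mathrm{sgn}^{\otimes n}$. Poincaré duality gives
$$H^i(B_k(M);G)\cong H^{BM}_{nk-i}\big(B_k(M);L_k\otimes\mathrm{sgn}^{\otimes n}\otimes G\big).$$
For even $n$, apply Proposition 4.1 and Theorem 4.2.

For odd $n$, Proposition 4.1 shows that the relevant complex is $N\Lambda^k(\mathcal V)\simeq N\Lambda^k(KV)$. The décalage theorem of Quillen and Illusie [Il, I.4.3.2.1] states that
$$N\Lambda^k(KC)[k]\simeq N\mathrm{Sym}^k(K(C[1]))$$
for any non-negatively graded complex $C$ of flat modules. Take $C=V$, and apply Proposition 3.2 to $V[1]$. ∎

*Proof of Corollary 1.2.* A finitely generated abelian group is determined by its localizations. For odd $n$, the complex $\mathcal C$ depends only on $V$, which is determined by $n$ and $H_*(M;\mathbb Z)$ through Poincaré duality. For even $n$, Theorem 1.1 holds for any minimal models and any representative $\Delta$ of the diagonal. Two manifolds with isomorphic pairings in the derived category therefore admit the same data $(V,W,\Delta)$ at every prime.

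For the last claim, (1) and (2) show that $\mathcal C/p$ depends only on the reduction of $\Delta$ mod $p$. By minimality, this reduction is dual to the cup product on mod $p$ cohomology. ∎

**Remark 4.3.** The isomorphisms depend on choices. They cannot be natural in the cohomology of $M$, since homeomorphisms acting trivially on it may act nontrivially on $H_*(B_k(M))$, even rationally (see [BS], [RW]).

### 4.3 Variations

Theorem 4.2 also gives integral forms of the twisted and relative theorems of [Kn1, §4.2].

**Corollary 4.4.**

1. *For $n$ of either parity, $H^i(B_k(M);\mathbb Z^w\otimes G)$ is given by the formula of Theorem 1.1(1), with $V$ formed using untwisted coefficients.*
2. *If $M$ is compact with boundary, then $H^i(B_k(M),\partial B_k(M);G)$ is given by the formulas of Theorem 1.1, with $V$ and $W$ modelling $C_*(M;R^w)$ and $C_*(M;R)$. Here $\partial B_k(M)$ consists of the configurations meeting $\partial M$.*

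*Proof.* For the first claim, take $L=\mathbb Z$ and use Poincaré duality. For the second, take $X'=\varnothing$ and $L=\mathbb Z^w$, and use Lefschetz duality for the topological manifold with boundary $B_k(M)$. ∎

## 5 Examples

### 5.1 Closed surfaces

We have $E_0=E_1=E_2=0$, so $\mathcal C=CE_p$ for every surface. For the closed orientable surface of genus $g$, the complex $V$ has zero differential and a basis $v$, $a_1,b_1,\dots,a_g,b_g$, $u$ in degrees $0$, $1$, $2$. For odd $p$, a suitably scaled basis of $W$ has images under $\delta$
$$v^2,\qquad va_j,\qquad vb_j,\qquad z=vu+\sum_ja_jb_j.$$
With (1), this describes the $p$-local cochains of all configuration spaces of the surface. We carry out the calculation in genus one.

*Proof of Theorem 1.3.* Work mod $p$. Since $v^2$ is not a zero divisor, we may cancel it against the generator that kills it, and so set $v^2=0$. Then $z^2=2vuab$, and $\gamma_m(z)=0$ for $m\ge3$.

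Write $s_i,t_i$ for the generators attached to $z$, and put $s=s_0$ and $t=t_1$. By (1), the complex is the tensor product of $\Lambda(s_1,s_2,\dots)\otimes\Gamma(t_2,t_3,\dots)$, with zero differential, and
$$\mathcal K=\mathbb F_p[v]/(v^2)\otimes\Lambda(a,b,s)\otimes\Gamma(u,\tilde a,\tilde b,t),$$
$$d\tilde a=va,\qquad d\tilde b=vb,\qquad ds=vu+ab,\qquad dt=\varepsilon\,vuabs.$$
Here $\varepsilon=0$ for $p\ge5$, and $\varepsilon=2$ for $p=3$. In terms of cohomological degree and weight, the generators contribute the following monomials.

| $u$ | $a,b$ | $v$ | $\tilde a,\tilde b$ | $s_i$ | $t_i$ |
|---|---|---|---|---|---|
| $y$ | $xy$ | $x^2y$ | $x^2y^2$ | $x^{2p^i-1}y^{2p^i}$ | $x^{2p^i-2}y^{2p^i}$ |

Put $\Omega^j=\Lambda^j(a,b)\otimes\Gamma(u,\tilde a,\tilde b,t)$ and $\kappa=a\,\partial_{\tilde a}+b\,\partial_{\tilde b}$, where a partial derivative lowers a divided power by one. The sequence
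$$0\to\Gamma(u,t)\to\Omega^0\xrightarrow{\kappa}\Omega^1\xrightarrow{\kappa}\Omega^2\to0$$
is exact. Choose splittings $\Omega^0=\Gamma(u,t)\oplus I$ and $\Omega^1=\kappa I\oplus J$ involving only the variables $a,b,\tilde a,\tilde b$.

We have $H(\mathcal K/v)=\Omega^0\oplus\Omega^1\oplus\Omega^1s\oplus\Omega^2s$. The connecting map of $v\mathcal K\to\mathcal K\to\mathcal K/v$ is an endomorphism of this space. It vanishes on $\Omega^1\oplus\Omega^2s$, and on $\Omega^0\oplus\Omega^1s$ it is
$$f+\alpha s\longmapsto(\kappa f-u\alpha)+(\kappa\alpha+\varepsilon uab\,\partial_tf)s.$$
Write $f=c+f'$ and $\alpha=\kappa h+\eta$, with $c\in\Gamma(u,t)$, $f',h\in I$, and $\eta\in J$. The image vanishes exactly when
$$f'=uh,\qquad\kappa\eta=-\varepsilon uab\,\partial_tf,\qquad u\eta=0.$$
The first two equations determine $f'$ and $\eta$ from $c$ and $h$. Since $\varepsilon u^3=0$ for every odd $p$, the third reduces to $\varepsilon u^2\partial_tc=0$.

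If $\varepsilon=0$, this condition is empty. Adding kernel and cokernel gives
$$H(\mathcal K)\cong\Gamma(u,t)\oplus(\kappa I)s\oplus\Omega^1\oplus\Omega^2s\oplus v\,(\Omega^0\oplus J\oplus\Omega^1s),$$
whose series is $\mathcal P_0/(1-x^{2p-2}y^{2p})$.

If $p=3$, the rank of the connecting map increases by the rank of $u^2\partial_t$ on $\Gamma(u,t)$. This is one for each monomial $\gamma_{3i}(u)\gamma_j(t)$ with $i\ge0$ and $j\ge1$. The series therefore decreases by
$$\frac{(1+x)x^4y^6}{(1-y^3)(1-x^4y^6)}.$$
Multiplying by the series of the remaining generators completes the proof. ∎

The universal coefficient theorem now recovers the torsion thresholds of [IR] and gives information in cases left open there. For $p\ge5$, the coefficient of $y^{2p}$ in $\mathcal P_p-\mathcal P_0$ is $x^{2p-2}(1+x)$. So the $p$-primary torsion of $H_*(B_{2p}(S^1\times S^1);\mathbb Z)$ is a single cyclic group, in degree $2p-2$.

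The first nonzero term of $\mathcal P_3-\mathcal P_0$ is $x^4(1+x)^3y^7$. So $3$-torsion first appears at $k=7$, with one, two, and one cyclic summands in degrees $4$, $5$, and $6$.

### 5.2 Two four-manifolds

We show that cochains cannot be replaced by cohomology in the integral part of Corollary 1.2. Let $p$ be odd, and choose closed oriented smooth $4$-manifolds $N_1$ and $N_2$ with fundamental groups $\mathbb Z/p*\mathbb Z/p$ and $\mathbb Z/p\times\mathbb Z/p$. After connected sums with copies of $\pm\mathbb{CP}^2$, their intersection forms are odd and indefinite of the same rank and signature, hence isomorphic.

Let $M_i$ be $N_i$ with a point removed. Both manifolds have first homology $(\mathbb Z/p)^2$, and the intersection form accounts for all products in $H_c^*(M_i;\mathbb Z)$. These two rings are therefore isomorphic.

On the other hand, Theorem 1.1 in weight $2$ gives
$$\dim H^6(B_2(M_i);\mathbb F_p)=3-\operatorname{rank}\big(\Lambda^2H^1(N_i;\mathbb F_p)\to H^2(N_i;\mathbb F_p)\big).$$
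Since $H^2(\pi_1N_i;\mathbb F_p)$ injects into $H^2(N_i;\mathbb F_p)$, the rank may be computed in group cohomology. It is $0$ for $N_1$ and $1$ for $N_2$. Hence $B_2(M_1)$ and $B_2(M_2)$ have different integral homology.

## 6 Two Results on Operations

It remains to prove the facts used in Step 3 of Theorem 4.2. Throughout this section, $p$ is odd and the ground ring is $\mathbb F_p$. Both facts belong to the theory of operations on simplicial commutative algebras developed by Cartan, Bousfield, and Dwyer. In particular, the second is an odd-primary counterpart of the product formula in [Dw]. We give direct proofs.

### 6.1 Additivity

**Proposition 6.1.** *Every Cartan operation is additive.*

*Proof.* Additivity can be checked on the sum $\iota'+\iota''$ of the generators of a free simplicial algebra on two classes. By §3.2, a Cartan operation on classes of degree $d+1$ is represented in $\mathrm{Bar}(S(\mathbb F_p\iota_d))$ by $[c]$ or by $[a^{p-1}|a]$. Here $c$ and $a$ are cycles of positive weight, and $a$ has positive even degree.

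Consider $[c]$ first. By the Künneth theorem, $c(\iota'+\iota'')-c(\iota')-c(\iota'')$ is a sum of products of classes of positive weight. The suspension $c\mapsto[c]$ is natural and linear, and it kills such products, since $[c'c'']=\pm d[c'|c'']$. Hence $[c]$ is additive.

Now let $m=|a|$. The cycle $a$ determines a map $\mathrm{Sym}(K\mathbb F_p\iota_m)\to\mathrm{Sym}(K\mathbb F_p\iota_d)$ of augmented simplicial algebras. Applying $\mathbb F_p/\!/(-)$ shows that $[a^{p-1}|a]=\varphi([a])$ in homotopy, where $\varphi=[\iota_m^{p-1}|\iota_m]$ is an operation of weight $p$ on classes of odd degree $m+1$. Since $[a]$ is additive by the first case, it suffices to treat $\varphi$.

Put $X=K\mathbb F_p\iota_{m+1}$. The failure of additivity of $\varphi$ lies in
$$\bigoplus_{0<i<p}\pi_*\mathrm{Sym}^i(X)\otimes\pi_*\mathrm{Sym}^{p-i}(X).$$
For $2\le i<p$ we have $\pi_*\mathrm{Sym}^i(X)=((\pi_*X)^{\otimes i})_{\Sigma_i}=0$, because $m+1$ is odd. Since $p\ge3$, one of $i$ and $p-i$ is at least $2$, so the sum vanishes. ∎

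### 6.2 Products

**Proposition 6.2.** *Let $\mathcal A$ be a simplicial commutative $\mathbb F_p$-algebra, and let $x\in\pi_a\mathcal A$ and $y\in\pi_b\mathcal A$ with $b>0$. Assume that $a>0$ or that $x^p=0$. Then $\theta(xy)=0$ for every operation $\theta$ of weight $p^j$ with $j\ge1$.*

*Proof.* If $a=0$, represent $x$ by an element of $\mathcal A_0$. Homogeneity gives $\theta(xy)=x^{p^j}\theta(y)=0$.

Assume that $a>0$. Let $X$ and $Y$ be the reduced linearizations of the simplicial spheres $S^a$ and $S^b$, mapped to $\mathcal A$ by $x$ and $y$. Then $X\otimes Y\simeq K\mathbb F_p\iota_{a+b}$, and the product map $X\otimes Y\to\mathcal A$ represents $xy$. We show that $\mathrm{Sym}^{p^j}(X\otimes Y)\to\mathcal A$ is zero on homotopy.

*Reduction to weight $p$.* Put $q=p^{j-1}$. The subgroup $\Sigma_p^{\,q}\rtimes\Sigma_q$ has index prime to $p$ in $\Sigma_{pq}$. The transfer therefore gives a natural section of the multiplication $\mathrm{Sym}^q\,\mathrm{Sym}^p\to\mathrm{Sym}^{pq}$. A map of simplicial vector spaces that is zero on homotopy is nullhomotopic, and $\mathrm{Sym}^q$ preserves nullhomotopic maps. So it suffices to treat $\mathrm{Sym}^p(X\otimes Y)\to\mathcal A$.

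This map factors through $\mathrm{Sym}^p(X)\otimes\mathrm{Sym}^p(Y)$. By the transfer for the cyclic subgroup $C_p\le\Sigma_p$, it is enough to show that
$$\big((X\otimes Y)^{\otimes p}\big)_{C_p}\longrightarrow(X^{\otimes p})_{C_p}\otimes(Y^{\otimes p})_{C_p}$$
is zero on homotopy. This is the map induced on reduced homology by
$$(S^a\wedge S^b)^{\wedge p}/C_p\longrightarrow(S^a)^{\wedge p}/C_p\wedge(S^b)^{\wedge p}/C_p.\tag{7}$$

*The map (7).* Let $U$ and $U'$ be the unit spheres in the sums of $a$ and of $b$ copies of the reduced real regular representation of $C_p$. The action on each is free, so $\ell=U/C_p$ and $\ell'=U'/C_p$ are lens spaces. The map (7) is the $(a+b+1)$-fold suspension of the quotient map of joins
$$\rho:(U*U')/C_p\longrightarrow\ell*\ell'.$$
The target is the double mapping cylinder of $\ell\leftarrow\ell\times\ell'\to\ell'$. The source is that of $\ell\leftarrow Z\to\ell'$, where $Z=(U\times U')/C_p$. We compare their Mayer–Vietoris sequences.

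The inclusions of $\ell$ and $\ell'$ in their join are nullhomotopic. So every reduced cohomology class of $\ell*\ell'$ is the coboundary of some $\xi\in H^*(\ell\times\ell')$. The cohomology of $BC_p$ surjects onto that of each lens space, and the projections $Z\to\ell$ and $Z\to\ell'$ are maps over $BC_p$. By the Künneth theorem, the pullback of $\xi$ to $Z$ comes from $BC_p$, and hence from $\ell$. Its coboundary therefore vanishes.

Thus $\rho$ is zero on reduced cohomology, and so also on reduced homology. ∎
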